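\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\PP{\mathrm{P}}
\def\mD{\mathcal{D}}
\def\bk{\mathbf{k}}
\def\d{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\ve{\varepsilon}
\def\Ai{\mathrm{Ai}}
\def\re{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{\bfseries Correlation functions of the Hall--Littlewood measure\\ and the edge of Macdonald measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matsumoto expressed the correlation functions of the shifted Schur measure as pfaffians, and deduced that the rows of a shifted Plancherel partition converge to the Airy ensemble. We extend both results to measures with no known pfaffian or determinantal structure. We give a formula for the correlation functions of the Hall--Littlewood measure for every $-1\le t<1$, which collapses to his pfaffian at $t=-1$. We prove that the rows of the Macdonald version of the Plancherel measure converge jointly to the Airy ensemble for all $q,t\in(-1,1)$, and also for $t=-1$, $0\le q<1$. This follows from a local limit theorem for Macdonald measures with two equal specializations, which includes multicritical edges. As an application we give a general condition for the asymptotics of $\bE(\lambda_1)$ that Matsumoto observed in examples.

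\smallskip\noindent
\textbf{2020 Mathematics Subject Classification}: Primary 60C05; Secondary 05E05.

\noindent
\textbf{Key Words and Phrases}: Hall--Littlewood measure, Macdonald measure, correlation functions, vertex operators, Plancherel measures, Airy ensemble.
\end{abstract}

\section{Introduction}

The longest increasing subsequence of a uniform permutation of $N$ letters has the same law as the first row of a Plancherel random partition $\lambda$ of $N$. Its fluctuations follow the Tracy--Widom distribution \cite{BDJ}. More generally \cite{BOO,Joh,Ok1}, the variables $(\lambda_i-2\sqrt N)/N^{1/6}$ converge jointly to the \emph{Airy ensemble} $\zeta_1>\zeta_2>\cdots$, the determinantal point process with kernel
$$
K_{\mathrm{Airy}}(x,y)=\int_0^\infty\Ai(x+s)\Ai(y+s)\,\d s .
$$
The determinantal structure used in \cite{BOO} is shared by all Schur measures \cite{Ok2}.

For the shifted Schur measure of Tracy and Widom \cite{TW}, Matsumoto \cite[Theorem 3.1]{Mat} proved that the correlation functions are pfaffians. He deduced that $(\lambda_i-2\sqrt{2N})/(2N)^{1/6}$ converges to the Airy ensemble under the shifted Plancherel measure \cite[Theorem 4.1]{Mat}. He also considered the Hall--Littlewood measure, which joins the Schur measure ($t=0$) to the shifted one ($t=-1$), and posed a problem about the mean of its first row.

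Later work inside the determinantal and pfaffian classes includes the shifted Schur process \cite{Vul}, the $t$-Schur and shifted $t$-Schur measures \cite{GJZ,Lee}, and multicritical edges \cite{BBW,KZ,AK}. Less is known for general Macdonald measures \cite{BC}, which have two parameters $(q,t)$. Dimitrov \cite{Dim} obtained the Tracy--Widom law for the first \emph{column} of certain Hall--Littlewood measures with $t>0$. Borodin \cite{Bor} showed that, for a class of specializations, the asymptotic law of the first column does not depend on $q$. By transposition this also gives the first row of the dual measures. Aggarwal, Corwin and Hegde \cite{ACH} proved convergence to the Airy line ensemble for the columns of a Hall--Littlewood process with $t>0$, or equivalently for rows at $t=0$. For all $0\le q,t<1$, Gorin \cite{Gor} recently proved the law of large numbers for $\lambda_i/N$, which in the Plancherel case says that $\lambda_i=o(N)$. For fixed parameters outside the cases $q=t$, $t=0$ and $(q,t)=(0,-1)$, we know of no earlier limit law for the second row at such an edge.

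In this paper we first calculate the correlation functions of the Hall--Littlewood measure for all $t\in[-1,1)$ and arbitrary specializations $X,Y$ (Theorem \ref{corHL}). We then prove that, under the Macdonald version of the Plancherel measure,
$$
\frac{\lambda_i-2\sqrt{cN}}{(cN)^{1/6}},\qquad c=\frac{1-t}{1-q},\qquad i=1,2,\dots,
$$
converge jointly to the Airy ensemble for every $(q,t)$ in
$$
\mD=(-1,1)^2\cup\bigl([0,1)\times\{-1\}\bigr)
$$
(Theorem \ref{mainthm}). The two limit theorems recalled above are the cases $q=t$ and $(q,t)=(0,-1)$. We deduce this from a local limit theorem for Macdonald measures with $X=Y$ (Theorem \ref{local}). The final section concerns Matsumoto's problem on $\bE(\lambda_1)$. Our limit theorems use $X=Y$ in an essential way, and we do not treat the asymptotics for $X\ne Y$.

As in \cite{Ok2,Mat}, we write probabilities as matrix elements of operators. In place of free fermions we use Jing's vertex operators \cite{Jing} and a $(q,t)$-analogue of them. Expanding observables in normally ordered products of such operators is an idea from the quantum Gelfand--Levitan method \cite{CTW}. That interacting particles should become free fermions at a dilute edge was argued on physical grounds by St\'ephan \cite{Ste}. The new tool that turns this into a proof is the set of operator inequalities in Proposition \ref{three}.

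\section{Macdonald measures}

We recall what we need from \cite[III, VI]{Mac}. Fix $(q,t)\in\mD$ and put
$$
c_n=\frac{1-t^n}{1-q^n},\qquad
f(x)=\exp\Bigl(\sum_{n\ge1}\frac{c_n}{n}x^n\Bigr)=\frac{(tx;q)_\infty}{(x;q)_\infty}.
$$
Let $\Lambda$ be the real polynomial ring in those power sums $p_n$ for which $c_n\neq0$. Thus only odd $n$ occur when $t=-1$. Give $\Lambda$ the positive definite scalar product with $\|1\|=1$ and $p_n^*=(n/c_n)\,\partial/\partial p_n$. Define $g_n$ by $\sum_ng_nz^n=\exp(\sum_nc_np_nz^n/n)$.

The Macdonald functions $Q_\lambda$ are orthogonal, and
\begin{equation}\label{norm}
\|Q_\lambda\|^2=b_\lambda=\prod_{s\in\lambda}b_\lambda(s),\qquad
b_\lambda(s)=\frac{1-q^{a(s)}t^{l(s)+1}}{1-q^{a(s)+1}t^{l(s)}},
\end{equation}
where $a(s)$ and $l(s)$ are the arm and leg lengths. The Pieri rule \cite[VI (6.24)]{Mac} reads
\begin{equation}\label{pieri}
g_aQ_\mu=\sum_\lambda\psi_{\lambda/\mu}Q_\lambda .
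\end{equation}
Here $\lambda/\mu$ runs over horizontal strips of size $a$, and $\psi_{\lambda/\mu}$ is the product of $b_\mu(s)/b_\lambda(s)$ over the boxes that lie in a row, but not in a column, meeting the strip. These coefficients are nonnegative and continuous on $\mD$. Hence $Q_\lambda$ is a polynomial in the $g_n$ with continuous coefficients, and the case $t=-1$ is obtained by continuity. There $Q_\lambda=0$ unless $\lambda$ is strict, and \emph{when $t=-1$ all partitions are understood to be strict}. We put $P_\lambda=Q_\lambda/b_\lambda$ and $\mathbf e_\lambda=Q_\lambda/\sqrt{b_\lambda}$. The $\mathbf e_\lambda$ form an orthonormal basis.

A specialization $X$ is a choice of values $p_n(X)$. The Cauchy identity says that
$$
\Psi_X:=\exp\Bigl(\sum_n\frac{c_n}{n}p_n(X)p_n\Bigr)=\sum_\lambda P_\lambda(X)Q_\lambda .
$$
The \emph{Macdonald measure} is
\begin{equation}\label{measure}
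\PP(\{\lambda\})=\frac1ZQ_\lambda(X)P_\lambda(Y),\qquad
Z=\langle\Psi_X,\Psi_Y\rangle=\exp\Bigl(\sum_n\frac{c_n}np_n(X)p_n(Y)\Bigr).
\end{equation}
In general this is a formal measure, graded by the degree in $X$. It is a probability measure when $X=Y$ is real and $Z<\infty$. It is the Schur measure for $q=t$, the Hall--Littlewood measure for $q=0$, and the shifted Schur measure for $(q,t)=(0,-1)$.

\section{Correlation functions of the Hall--Littlewood measure}

Put
$$
J(z)=\exp\Bigl(\sum_n\frac{c_n}{n}\bigl(p_n(X)z^n-p_n(Y)z^{-n}\bigr)\Bigr).
$$
For $\bk=(k_1,\dots,k_n)\in\bZ^n$, let $R(\bk)$ be the coefficient of $\prod_iz_i^{k_i}w_i^{-k_i}$ in
\begin{equation}\label{R}
\prod_{i=1}^n\frac{J(z_i)}{J(w_i)}\cdot
\frac{\prod_{i,j=1}^nf(w_j/z_i)}{\prod_{i<j}f(z_j/z_i)f(w_i/w_j)},
\end{equation}
where each $f^{\pm1}$ is expanded in powers of its argument, and put $R(\emptyset)=1$. When $q=0$ we have $f(x)=(1-tx)/(1-x)$ and $b_\lambda=\prod_k(t;t)_{m_k(\lambda)}$, where $m_k(\lambda)$ is the multiplicity of $k$ in $\lambda$. For a finite set $A\subset\bZ_{>0}$, let $\rho(A)$ be the probability that every element of $A$ is a part of $\lambda$.

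\begin{thm}\label{corHL}
Let $q=0$ and $-1\le t<1$. For $A\neq\emptyset$ and $a=\min A$,
\begin{equation}\label{corformula}
\rho(A)=\sum_{\mu\supset A}\sum_{\nu}
\frac{(-1)^{\ell(\nu)}\,t^{\sum_k\binom{m_k(\nu)}2}}{b_\mu b_\nu}\,
R(\mu_1,\dots,\mu_{\ell(\mu)},\nu_{\ell(\nu)},\dots,\nu_1),
\end{equation}
where $\mu,\nu$ run over partitions all of whose parts are at least $a$, and $\mu\supset A$ means that every element of $A$ is a part of $\mu$. More precisely, for any $a\ge1$ and any $\mu$ with parts at least $a$, the inner sum is the probability that the parts of $\lambda$ that are at least $a$ form $\mu$. Only finitely many terms contribute to each degree.
\end{thm}

We introduce the operators for general $(q,t)$, since they are needed again in Section \ref{limits}. Put
$$
\Gamma_-(z)=\sum_ng_nz^n,\qquad
\Gamma_+(z)=\Gamma_-(z)^*=\exp\Bigl(\sum_nz^n\frac{\partial}{\partial p_n}\Bigr).
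$$
They satisfy
\begin{equation}\label{Gamma}
\Gamma_+(z)\Gamma_-(w)=f(zw)\Gamma_-(w)\Gamma_+(z),\qquad
\Gamma_+(z)\Psi_Y=e^{\sum_nc_np_n(Y)z^n/n}\,\Psi_Y .
\end{equation}
Define $H_k$, which raises the degree by $k$, and its adjoint by
\begin{align*}
H(z)&=\Gamma_-(z)\Gamma_+(z^{-1})^{-1}=\sum_{k\in\bZ}H_kz^k,\\
H^*(w)&=\Gamma_-(w)^{-1}\Gamma_+(w^{-1})=\sum_{k\in\bZ}H_k^*w^{-k}.
\end{align*}
In the product $H(z_1)\cdots H(z_n)H^*(w_n)\cdots H^*(w_1)$, move every $\Gamma_+$ to the right. By \eqref{Gamma} this produces the factors $f^{\pm1}$ of \eqref{R}, and the matrix element between $\Psi_X$ and $\Psi_Y$ supplies $Z$ and the factors $J^{\pm1}$. Therefore
\begin{equation}\label{Rop}
R(\bk)=\frac1Z\bigl\langle\Psi_X,\;H_{k_1}\cdots H_{k_n}H_{k_n}^*\cdots H_{k_1}^*\Psi_Y\bigr\rangle .
\end{equation}
For $k\ge0$, let $\Lambda_k$ be the span of the $Q_\lambda$ with $\lambda_1\le k$, and let $\Pi_k$ be the orthogonal projection onto it.

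\begin{proof}[Proof of Theorem \ref{corHL}]
For $q=0$ we have $H_kQ_\mu=Q_{(k,\mu)}$ whenever $k\ge\mu_1$; see \cite{Jing} or \cite[III (2.15)]{Mac}. For an operator $B$ put $T_k(B)=H_kBH_k^*$. Suppose first that $|t|<1$. If $\mu_1<k$, then $b_{(k^m,\mu)}=(t;t)_mb_\mu$. So $T_k^m/(t;t)_m$ sends the projection onto $Q_\mu$ to the projection onto $Q_{(k^m,\mu)}$, and
$$
\Pi_k=\sum_{m\ge0}\frac{T_k^m}{(t;t)_m}(\Pi_{k-1}).
$$
Since $T_k^m(B)$ vanishes in degrees less than $km$, Euler's identity inverts this relation:
\begin{equation}\label{euler}
\Pi_{k-1}=E(T_k)(\Pi_k),\qquad E(T)=\sum_{m\ge0}\frac{(-1)^mt^{\binom m2}}{(t;t)_m}T^m .
\end{equation}
When $t=-1$, the sum $H(z)H(w)+H(w)H(z)$ equals $2\sum_{j\in\bZ}(-w/z)^j$, by \eqref{Gamma} and $\Gamma_\pm(z)\Gamma_\pm(-z)=1$. Hence the $H_k$ with $k\ge1$ anticommute and $T_k^2=0$. The same relations then hold with the sums restricted to $m\le1$.

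Now $\Pi_k$ is the identity in degrees at most $k$. Iterating \eqref{euler} gives, in each degree,
$$
\Pi_{a-1}=E(T_a)E(T_{a+1})E(T_{a+2})\cdots(1).
$$
The projection onto the partitions whose parts $\ge a$ form $\mu$ is $b_\mu^{-1}T_{\mu_1}\cdots T_{\mu_{\ell(\mu)}}(\Pi_{a-1})$. Expand it, take the matrix element between $\Psi_X$ and $\Psi_Y$, and use \eqref{Rop}. This gives the inner sum in \eqref{corformula}, and summing over $\mu$ gives $\rho(A)$. The term indexed by $\mu,\nu$ has degree at least $|\mu|+|\nu|$.
\end{proof}

\begin{remark}
At $t=-1$ the $T_k$ commute. The sums over $\mu,\nu$ then give the factor $\frac12T_k(1-\frac12T_k)=\frac12T_k$ for $k\in A$, and $(1+\frac12T_k)(1-\frac12T_k)=1$ for $k\notin A$. Thus $\rho(\{k_1,\dots,k_n\})=2^{-n}R(\bk)$. In the variables $(y_1,\dots,y_{2n})=(z_1,\dots,z_n,-w_n,\dots,-w_1)$, the series \eqref{R} is
$$
\prod_iJ(y_i)\prod_{i<j}\frac{y_i-y_j}{y_i+y_j}=\mathrm{Pf}\Bigl(J(y_i)J(y_j)\frac{y_i-y_j}{y_i+y_j}\Bigr)_{i<j},
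$$
and we recover \cite[Theorem 3.1]{Mat}. At $t=0$, Cauchy's determinant identifies $R(\bk)$ with the determinant of Okounkov's kernel \cite{Ok2} at the points $k_i-i+\frac12$.
\qed
\end{remark}

\section{Limit distributions}\label{limits}

In this section $(q,t)\in\mD$ is arbitrary and fixed, and $X=Y$.

\subsection{A Macdonald version of the Plancherel measure}

Put $c=c_1$. Since $\|p_1^N\|^2=N!/c^N$, the formula
$$
\PP_N(\{\lambda\})=\frac{c^N}{N!}\langle p_1^N,\mathbf e_\lambda\rangle^2
$$
defines a probability measure on the partitions of $N$. It is the Plancherel measure for $q=t$, and the shifted Plancherel measure of \cite{Mat} for $(q,t)=(0,-1)$.

\begin{thm}\label{mainthm}
For every $(q,t)\in\mD$, the random variables
$$
\frac{\lambda_i-2\sqrt{cN}}{(cN)^{1/6}},\qquad i=1,2,\dots,
$$
under $\PP_N$ converge in joint distribution to the Airy ensemble as $N\to\infty$.
\end{thm}

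For $|q|,|t|<1$, transposition of $\lambda$ interchanges $q$ and $t$ \cite[VI (5.1)]{Mac}. So the theorem also holds for the columns, with $1/c$ in place of $c$.

\subsection{A local limit theorem}

Consider a sequence of real specializations $X$ with $c_np_n(X)=\theta a_n$, where $\theta\to\infty$ and the $a_n$ may vary along the sequence. Put $v(\varphi)=2\sum_na_n\cos n\varphi$. We assume that, for a fixed integer $d\ge1$ and constants $C_0$ and $r<1$,
\begin{equation}\label{hyp}
|a_n|\le C_0r^n,\qquad
C_0^{-1}\varphi^{2d}\le v(0)-v(\varphi)\le C_0\varphi^{2d}\quad(|\varphi|\le\pi).
\end{equation}
Then $v(0)-v(\varphi)=\beta\varphi^{2d}+O(\varphi^{2d+2})$ uniformly, with $C_0^{-1}\le\beta\le C_0$. The location and the scale of the edge are given by
$$
M=\theta v(0)=2\sum_nc_np_n(X),\qquad \ve=(\beta\theta)^{-1/(2d+1)} .
$$
Since $v$ has mean zero, $M$ is of order $\theta$. Define
$$
\sigma_d(u)=\frac{(-1)^{d+1}u^{2d+1}}{2d+1},\qquad
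\Ai_d(x)=\frac1{2\pi\ii}\int_{1+\ii\bR}e^{\sigma_d(u)-xu}\,\d u,
$$
and $K_d(x,y)=\int_0^\infty\Ai_d(x+s)\Ai_d(y+s)\,\d s$. This is the higher Airy kernel of \cite{BBW,KZ}, and $K_1=K_{\mathrm{Airy}}$. It is an orthogonal projection of infinite rank with finite trace on every half-line $(y,\infty)$. Hence \cite{Sos} its determinantal process is an infinite sequence $\zeta^{(d)}_1>\zeta^{(d)}_2>\cdots$.

\begin{thm}\label{local}
Assume \eqref{hyp}. Let $x_1>\dots>x_n$, and let $k_i$ be integers with $\ve(k_i-M)\to x_i$. Then
$$
\ve^{-n}\,\PP(\lambda_1=k_1,\dots,\lambda_n=k_n)
$$
converges to the joint density of $(\zeta^{(d)}_1,\dots,\zeta^{(d)}_n)$ at $(x_1,\dots,x_n)$. In particular, the variables $\ve(\lambda_i-M)$ converge in joint distribution to the $\zeta_i^{(d)}$. Moreover, for large $\theta$,
\begin{equation}\label{tail}
\PP(\lambda_1=k)\le C\ve\,e^{-2\ve(k-M)}\qquad(k\ge M).
\end{equation}
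\end{thm}

For $q=t$ and for $(q,t)=(0,-1)$, these are the edge limits found in \cite{BBW,KZ} and \cite{AK}. When $q\ne0$, the operator $H_k$ no longer simply adds a row. We shall show that it nearly does so when the new row is much longer than the others, and that the remaining configurations are rare.

\subsection{Estimates for the vertex operators}

In this subsection $C>0$ and $\gamma\in(|q|,1)$ depend only on $(q,t)$, and may increase from line to line.

\begin{lem}\label{tri}
Let $k,h\ge0$ and $l\in\bZ$.
\begin{enumerate}
\item[(a)] If $k\ge1$ and $\mu_1\le k$, then $\Pi_kH_kQ_\mu=Q_{(k,\mu)}$. If $l>k$, then $H_l^*\Lambda_k=0$.
\item[(b)] $H_l\Lambda_h$ lies in the span of the $Q_\lambda$ with $\lambda_2\le h$.
\item[(c)] If $l\le k$, then $H_l^*\Lambda_k\subset\Lambda_{2k-l}$.
\end{enumerate}
\end{lem}

\begin{proof}
Every $\lambda$ in \eqref{pieri} has $\lambda_1\ge a$. Equality holds only for $\lambda=(a,\mu)$, and then $\psi_{\lambda/\mu}=1$. By descending induction on $\lambda_1$ in each degree, $\Lambda_k^\perp$ is the ideal generated by the $g_a$ with $a>k$. In particular, adjoints of multiplication operators preserve $\Lambda_h$.

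Write $\Gamma_+(z^{-1})^{-1}F=\sum_{j\ge0}F_jz^{-j}$, so that $F_0=F$ and $H_lF=\sum_jg_{l+j}F_j$. This gives (a). If $F\in\Lambda_h$, then all $F_j\in\Lambda_h$, and \eqref{pieri} gives (b).

The map $\Gamma_+(z^{-1})^{-1}$ is a ring homomorphism. By \eqref{Gamma}, it sends $g_a$ to a linear combination of the $z^{-i}g_{a-i}$ with $i\ge0$. So $H_l(g_aF)$ is a sum of multiples of products $g_bg_{b'}$ with $b+b'\ge l+a$. If $a>2k-l$, then $b>k$ or $b'>k$. Thus $H_l\Lambda_{2k-l}^\perp\subset\Lambda_k^\perp$, which is (c).
\end{proof}

Put $\kappa=(t;q)_\infty/(q;q)_\infty>0$, so that $f(x)\sim\kappa/(1-x)$ as $x\to1$. The function
$$
S(x)=\frac{f(1/x)}{f(x)}=-x\,\frac{(qx;q)_\infty(t/x;q)_\infty}{(q/x;q)_\infty(tx;q)_\infty}=\sum_{j\in\bZ}s_jx^j
$$
is analytic near the unit circle. For $t=-1$ this is because the factors $1+x^{\pm1}$ cancel. Hence $|s_j|\le C\gamma^{|j|}$, and $S(1)=-1$.

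\begin{lem}\label{rel}
For $F\in\Lambda$ and $k\in\bZ$,
\begin{equation}\label{comm}
\|H_kF\|^2=\kappa\|F\|^2+\sum_ls_{l-k}\|H_l^*F\|^2 .
\end{equation}
If $|t|<1$, then also
\begin{equation}\label{exch}
H_{l'}^*H_l^*=\sum_js_jH_{l+j}^*H_{l'-j}^* .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $F$ is homogeneous. Put
$$
\mathcal N(z,w)=\Gamma_-(z)\Gamma_-(w)^{-1}\Gamma_+(z^{-1})^{-1}\Gamma_+(w^{-1}).
$$
Then $\eta(x)=\langle F,\mathcal N(z,xz)F\rangle$ is a Laurent polynomial in $x$ alone, and $\eta(1)=\|F\|^2$. By \eqref{Gamma},
\begin{align*}
\sum_l\|H_l^*F\|^2x^{-l}&=f(x)\eta(x)&&(0<|x|<1),\\
\sum_k\|H_kF\|^2x^{-k}&=f(1/x)\eta(x)&&(|x|>1).
\end{align*}
The only singularity of $f(1/x)\eta(x)=S(x)f(x)\eta(x)$ near the unit circle is a simple pole at $x=1$, with residue $\kappa\eta(1)$. Comparing the Laurent expansions on the two sides of the circle gives \eqref{comm}.

Next, $H^*(w')H^*(w)$ is $1/f(w/w')$ times an operator symmetric in $w,w'$, whose matrix elements are Laurent polynomials. For $|t|<1$, the series $1/f$ converges near the unit circle. Hence $H^*(w')H^*(w)=S(w/w')H^*(w)H^*(w')$, which is \eqref{exch}.
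\end{proof}

\begin{lem}\label{bounds}
Let $F\in\Lambda_k$ and $l\le k$. Then
\begin{equation}\label{one}
\|H_l^*F\|\le C(1+k-l)^{1/2}\|F\| .
\end{equation}
If $|t|<1$ and $l+l'\le2k$, then
\begin{equation}\label{two}
|q|^{2k-l-l'}\|H_{l'}^*H_l^*F\|\le C\gamma^{|k-l|+|k-l'|}\|F\| .
\end{equation}
\end{lem}

\begin{proof}
Let $\|F\|=1$. The sequence $\alpha_l=\|H_l^*F\|^2$ vanishes for $l>k$. It is bounded, because the coefficients of $f$ are bounded. Choose $x_0\in(\gamma,1)$ and then an integer $K\ge0$ such that
$$
\sum_{j\ge-K'}s_jx^j\le-\tfrac12\qquad\text{for all }K'\ge K\text{ and }x_0\le x<1 .
$$
This is possible since $S(1)=-1$. By \eqref{comm}, $0\le\kappa+\sum_ls_{l-m}\alpha_l$ for every $m$. Multiplying by $x^{k-m}$ and summing over $m\le k+K$, we get
$$
\frac12\sum_{l\le k}x^{k-l}\alpha_l\le\frac{\kappa x^{-K}}{1-x}.
$$
For a given $l$, take $1-x=(1-x_0)/(1+k-l)$. Then $x^{k-l}\ge x_0$, and \eqref{one} follows.

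Put $i=k-l$ and $i'=k-l'$, so that $i\ge0$ and $i+i'\ge0$. By Lemma \ref{tri}(c) and two applications of \eqref{one},
$$
\|H_{l'}^*H_l^*F\|\le C(1+i)^{1/2}(1+i+i')^{1/2}.
$$
This proves \eqref{two} when $i'\ge0$. If $i'<0$, only the terms $j\ge|i'|$ of \eqref{exch} act nontrivially on $F$. Applying the last bound to each of them gives $\|H_{l'}^*H_l^*F\|\le C\gamma^{|i'|}(1+i+i')^{1/2}$. The left side of \eqref{two} is then at most $C\gamma^i(1+i)^{1/2}$. Since $i\ge|i'|$, this proves \eqref{two} after increasing $\gamma$.
\end{proof}

For $k\ge1$ put $\Delta_k=\Pi_k-\Pi_{k-1}$, and define on $\Lambda_k$
$$
G_k=\sum_lq^{k-l}H_lH_l^*,\qquad
G_k'=\sum_{l,l'}q^{2k-l-l'}H_lH_{l'}H_{l'}^*H_l^* .
$$
By Lemma \ref{tri}, only $l\le k$ and $l+l'\le2k$ contribute, so no negative power of $q$ appears. We use $G_k'$ only when $q<0$, and hence only when $|t|<1$.

\begin{lem}\label{frame}
Every $F\in\Delta_k\Lambda$ can be written as $F=G_kF_1+G_k'F_2$, where $F_1$ and $F_2$ are obtained from $F$ by multiplying the coefficient of each $\mathbf e_\lambda$ by a number of modulus at most $C$. If $q\ge0$, then $F_2=0$.
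\end{lem}

\begin{proof}
Suppose first that $q\ne0$. Then
$$
\xi(z):=\mathcal N(z,qz)=\exp\Bigl(\sum_n\frac{1-t^n}np_nz^n\Bigr)\exp\Bigl(\sum_n(q^{-n}-1)z^{-n}\frac\partial{\partial p_n}\Bigr).
$$
We use the free field form of the first two Macdonald operators \cite{Shi,FHHSY}, with $(q,t)$ replaced by $(q^{-1},t^{-1})$. This replacement does not change $P_\lambda$. Let $[\,\cdot\,]_1$ denote the constant term, and let $:\ :$ place all derivatives on the right. For $|t|<1$, with $x=z_2/z_1$ and $y_i=q^{-\lambda_i}t^{i-1}$ $(i\ge1)$, the result states that
\begin{align*}
[\xi(z)]_1\,Q_\lambda&=(1-t)\,e_1(y)\,Q_\lambda,\\
t\Bigl[\frac{1-x}{1-tx}:\!\xi(z_1)\xi(z_2)\!:\Bigr]_1Q_\lambda&=(1-t)(1-t^2)\,e_2(y)\,Q_\lambda,
\end{align*}
where $e_1,e_2$ are the elementary symmetric functions.

Since $H(z)H^*(qz)=f(q)\xi(z)$, we have $G_k=q^kf(q)[\xi(z)]_1$. So, for $\lambda_1\le k$,
\begin{equation}\label{eigen}
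G_kQ_\lambda=f(q)E_\lambda Q_\lambda,\qquad
E_\lambda=(1-t)e_1(q^ky)=1-(1-q)\sum_{j=1}^kq^{k-j}t^{\lambda_j'} .
\end{equation}
With the last expression for $E_\lambda$, this extends by continuity to $t=-1$ and to $q=0$. Now let $\lambda_1=k$. If $q\ge0$, then $E_\lambda\ge(1-q)(1-t^{\lambda_k'})$. This is bounded below by a positive constant, because $\lambda'_k\ge1$, and $\lambda_k'=1$ when $t=-1$. The lemma follows in this case.

Let $q<0$. Put $w_i=qz_i$ and $|z_i|=1$ in $H(z_1)H(z_2)H^*(w_2)H^*(w_1)$. The matrix elements converge absolutely there. Since $f(qx)/f(x)=(1-x)/(1-tx)$, we get
\begin{align*}
G_k'&=q^{2k}f(q)^2\Bigl[\frac{(1-x)(1-x^{-1})}{(1-tx)(1-tx^{-1})}:\!\xi(z_1)\xi(z_2)\!:\Bigr]_1\\
&=\frac{2q^{2k}f(q)^2}{1+t}\Bigl[\frac{1-x}{1-tx}:\!\xi(z_1)\xi(z_2)\!:\Bigr]_1 ,
\end{align*}
where the second equality comes from symmetrizing in $z_1,z_2$. Hence $tG_k'Q_\lambda=2f(q)^2(1-t)^2e_2(q^ky)Q_\lambda$, and
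$$
\bigl(f(q)E_\lambda G_k-tG_k'\bigr)Q_\lambda=f(q)^2(1-t)^2\Bigl(\sum_i(q^ky_i)^2\Bigr)Q_\lambda .
$$
The sum on the right is at least $(q^ky_1)^2=1$, and $E_\lambda$ is bounded. This proves the lemma.
\end{proof}

Define $V_k\mathbf e_\mu=\mathbf e_{(k,\mu)}$ if $\mu_1<k$, and $V_k\mathbf e_\mu=0$ otherwise. For $1\le L\le k$, let $B_{k,L}$ be the projection onto the span of the $\mathbf e_\lambda$ with $\lambda_1=k$ and $\lambda_2>k-L$. Then
\begin{equation}\label{split}
\Delta_k=B_{k,L}+V_k\Pi_{k-L}V_k^* .
\end{equation}

\begin{prop}\label{three}
Let $\Phi\in\Lambda$ and $1\le L\le k$, and put
$$
W_k(\Phi)=\sum_{l,l'}\gamma^{|k-l|+|k-l'|}\|H_{l'}^*H_l^*\Phi\|^2 .
$$
Then
\begin{gather}
\|\Delta_k\Phi\|^2\le C\sum_{l\le k}\gamma^{k-l}\|H_l^*\Phi\|^2+CW_k(\Phi),\label{I}\\
\|B_{k,L}\Phi\|^2\le C\sum_{l\le k}\gamma^{k-l}\sum_{j=k-L+1}^{2k-l}\|\Delta_jH_l^*\Phi\|^2+CW_k(\Phi),\label{II}\\
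\|\Pi_{k-L}(V_k^*-\kappa^{-1/2}H_k^*)\Phi\|\le C\gamma^L\|\Phi\| .\label{III}
\end{gather}
\end{prop}

\begin{proof}
Take $F=\Delta_k\Phi$ or $F=B_{k,L}\Phi$. By Lemma \ref{frame},
$$
\|F\|^2=\langle F,\Phi\rangle=\sum_lq^{k-l}\langle H_l^*F_1,H_l^*\Phi\rangle
+\sum_{l,l'}q^{2k-l-l'}\langle H_{l'}^*H_l^*F_2,H_{l'}^*H_l^*\Phi\rangle .
$$
Lemma \ref{bounds} and the Cauchy--Schwarz inequality give \eqref{I}. If $F=B_{k,L}\Phi$, then $F_1$ also lies in the range of $B_{k,L}$. By Lemma \ref{tri}(b) and (c), the vector $H_l^*F_1$ is then orthogonal to $\Lambda_{k-L}$ and lies in $\Lambda_{2k-l}$. So we may replace $H_l^*\Phi$ by $(\Pi_{2k-l}-\Pi_{k-L})H_l^*\Phi$ in the first sum, and \eqref{II} follows.

For \eqref{III}, let $F\in\Lambda_{k-L}$ be a unit vector. If $\mu_1\le k-L$, then $\mu'_{k-a}=0$ for $a<L$, so \eqref{norm} gives
$$
\frac{b_{(k,\mu)}}{b_\mu}=\prod_{a=0}^{k-1}\frac{1-q^at^{\mu'_{k-a}+1}}{1-q^{a+1}t^{\mu'_{k-a}}}=\kappa+O(\gamma^L).
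$$
By Lemma \ref{tri}(a), it follows that $\|\Pi_kH_kF-\kappa^{1/2}V_kF\|\le C\gamma^L$. On the other hand, \eqref{comm} and \eqref{one} give
$$
\|H_kF\|^2=\kappa+\sum_{l\le k-L}s_{l-k}\|H_l^*F\|^2=\kappa+O(\gamma^L).
$$
Therefore $\|(1-\Pi_k)H_kF\|^2=O(\gamma^L)$. After increasing $\gamma$, we obtain $\|H_kF-\kappa^{1/2}V_kF\|\le C\gamma^L$. Taking adjoints proves \eqref{III}.
\end{proof}

All the operators involved are homogeneous. Summing over degrees therefore extends the proposition to the Hilbert space completion of $\Lambda$.

\subsection{The proof of Theorem \ref{local}}

Constants may now also depend on $n$ and on the constants in \eqref{hyp}, and $\theta$ is large. Put $\Psi=Z^{-1/2}\Psi_X$, so that $\PP(\{\lambda\})=\langle\Psi,\mathbf e_\lambda\rangle^2$. For $\bk\in\bZ^n$ put
$$
\Phi_\bk=\kappa^{-n/2}H_{k_n}^*\cdots H_{k_1}^*\Psi,\qquad \hat k=\ve(k-M).
$$
Write $D(x_1,\dots,x_n)=\det(K_d(x_i,x_j))$ and $\omega(x)=\max(e^{-2x},e^{-Cx})$.

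\begin{lem}\label{asym}
For all $\bk\in\bZ^n$ we have $\ve^{-n}\|\Phi_\bk\|^2\le C\prod_i\omega(\hat k_i)$. If $\hat k_i\to x_i$, then $\ve^{-n}\|\Phi_\bk\|^2\to D(x_1,\dots,x_n)$.
\end{lem}

\begin{proof}
By \eqref{Rop}, $\|\Phi_\bk\|^2=\kappa^{-n}R(\bk)$. We extract the coefficient in \eqref{R} by integrating over the circles
$$
z_i=e^{\ve u_i},\quad w_i=e^{\ve u_i'},\qquad \re u_i=-\re u_i'=n+1-i,
$$
with imaginary parts in $[-\pi/\ve,\pi/\ve]$. The formal identity holds numerically: after replacing each $p_j(X)$ by $s^jp_j(X)$, the integral and $Z$ are analytic in $s$ in a disc of radius greater than $1$.

We have $J(e^{u})e^{-ku}=\exp(\theta\sigma(u)-(k-M)u)$, where $\sigma$ is odd and $\sigma'(u)=v(\ii u)-v(0)$. Thus $\theta\sigma(\ve u)\to\sigma_d(u)$. For $|\varphi|\le\pi$ and small $s\ge0$, the hypothesis \eqref{hyp} and Young's inequality give
$$
\re\sigma'(s+\ii\varphi)\le-C_0^{-1}\varphi^{2d}+Cs(s+|\varphi|)^{2d-1}\le-\tfrac12C_0^{-1}\varphi^{2d}+Cs^{2d}.
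$$
Integrate in $s$, starting from $\re\sigma(\ii\varphi)=0$. We find that $\re\theta\sigma(\ve u_i)\le C-C^{-1}|u_i|^{2d}$ on the contours. Since $\sigma$ is odd, $-\re\theta\sigma(\ve u_i')$ obeys the same bound with $|u_i'|$.

Each argument of $f$ in \eqref{R} has the form $x=e^{-\ve u}$ with $1\le\re u\le2n$. For such $x$,
$$
|f(x)|\le\frac C\ve,\qquad \frac1{|f(x)|}\le C\,\frac{|1-x|}{|1-tx|}\le C\ve|u|^2 .
$$
For $t=-1$, the last bound holds because $|1+x|\ge\ve/C$ always, while $|1+x|\le1$ forces $|u|\ge1/(C\ve)$. The powers of $\ve$ from the differentials and from the factors $f^{\pm1}$ combine to $\ve^{2n-n^2+n(n-1)}=\ve^n$. Also $|e^{-\hat k_i(u_i-u_i')}|\le\omega(\hat k_i)$. This proves the bound, and it permits dominated convergence.

Since $f(e^{-\ve u})\sim\kappa/(\ve u)$, the factors $f^{\pm1}$ multiplied by $(\ve/\kappa)^n$ converge to
$$
\frac{\prod_{i<j}(u_i-u_j)(u_j'-u_i')}{\prod_{i,j}(u_i-u_j')}=\det\Bigl(\frac1{u_i-u_j'}\Bigr).
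$$
Finally, writing $(u-u')^{-1}=\int_0^\infty e^{-s(u-u')}\d s$ shows that
$$
\frac1{(2\pi\ii)^2}\iint\frac{e^{\sigma_d(u)-xu-\sigma_d(u')+yu'}}{u-u'}\,\d u\,\d u'=K_d(x,y)
$$
for vertical contours with $\re u>0>\re u'$. Expanding the determinant gives the limit.
\end{proof}

Note that $\omega(x+s)\le e^{C|s|}\omega(x)$. The geometric weights in Proposition \ref{three} absorb such factors when $\ve$ is small. So \eqref{I} and Lemma \ref{asym} give, for all $\bk\in\bZ^n$ and $j\ge1$,
\begin{equation}\label{dom}
\|\Delta_j\Phi_\bk\|^2\le C\ve^{n+1}\omega(\hat\jmath)\prod_i\omega(\hat k_i).
\end{equation}
The case $n=0$ is \eqref{tail}.

Take $L=\lfloor\ve^{-1/2}\rfloor$, and suppose that $\hat k$ and the $\hat k_i$ stay bounded. Apply \eqref{II} to $\Phi_\bk$. We have $W_k(\Phi_\bk)=O(\ve^{n+2})$ by Lemma \ref{asym}, and we bound the first sum by \eqref{dom} for the sequences $(\bk,l)$. This gives $\|B_{k,L}\Phi_\bk\|^2=O(L\ve^{n+2})$. Since $\gamma^L$ is smaller than any power of $\ve$, \eqref{split} and \eqref{III} now yield
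\begin{equation}\label{step}
\|\Delta_k\Phi_\bk\|^2=\|\Pi_{k-L}\Phi_{(\bk,k)}\|^2+o(\ve^{n+1}).
\end{equation}

For $x\in\bR^n$ and $y\in\bR$, define
$$
U(x;y)=\sum_{j\ge0}(-1)^j\int_{y<y_1<\dots<y_j}D(x,y_1,\dots,y_j)\,\d y_1\cdots\d y_j .
$$
Put $\tau(y)=\int_y^\infty K_d(s,s)\,\d s$. By Hadamard's inequality the series converges absolutely, and $|U(x;y)|\le e^{\tau(y)}\prod_iK_d(x_i,x_i)$. By inclusion--exclusion, $U(x;x_n)$ is the joint density of $(\zeta^{(d)}_1,\dots,\zeta^{(d)}_n)$ at $x_1>\dots>x_n$.

\begin{lem}\label{gap}
If $\hat k_i\to x_i$ and $\hat h\to y$, then $\ve^{-n}\|\Pi_h\Phi_\bk\|^2\to U(x;y)$.
\end{lem}

\begin{proof}
Let $\delta(x;y)$ be the upper limit of $|\ve^{-n}\|\Pi_h\Phi_\bk\|^2-U(x;y)|$ as $\theta\to\infty$, $\hat k_i\to x_i$ and $\hat h\to y$. This function is upper semicontinuous. Lemma \ref{asym} gives $\delta(x;y)\le2e^{\tau(y)}\prod_iK_d(x_i,x_i)$. Compare the identities
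\begin{align*}
\|\Pi_h\Phi_\bk\|^2&=\|\Phi_\bk\|^2-\sum_{k>h}\|\Delta_k\Phi_\bk\|^2,\\
U(x;y)&=D(x)-\int_y^\infty U(x,y_1;y_1)\,\d y_1 .
\end{align*}
Regard $\ve^{-n}$ times the sum as the integral of a step function, which is dominated by \eqref{dom}. Since $\ve L\to0$, Lemma \ref{asym}, \eqref{step} and Fatou's lemma give
$$
\delta(x;y)\le\int_y^\infty\delta(x,y_1;y_1)\,\d y_1 .
$$
Iterating $j$ times, we get $\delta(x;y)\le2e^{\tau(y)}\prod_iK_d(x_i,x_i)\cdot\tau(y)^j/j!$. Letting $j\to\infty$ shows that $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For large $\theta$ we have $k_{i+1}\le k_i-L$, and
$$
\PP(\lambda_1=k_1,\dots,\lambda_n=k_n)=\|\Delta_{k_n}V_{k_{n-1}}^*\cdots V_{k_1}^*\Psi\|^2 .
$$
We may insert $\Pi_{k_i-L}$ to the left of each $V_{k_i}^*$ without changing this vector. By \eqref{III} we can then replace $V_{k_1}^*,V_{k_2}^*,\dots$ in turn by $\kappa^{-1/2}H_{k_1}^*,\kappa^{-1/2}H_{k_2}^*,\dots$, with total error $O(\gamma^L)$. By \eqref{step} and Lemma \ref{gap}, the probability therefore equals
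$$
\|\Delta_{k_n}\Phi_{(k_1,\dots,k_{n-1})}\|^2+O(\gamma^L)=\ve^n\bigl(U(x;x_n)+o(1)\bigr).
$$
The limit is a probability density, so Scheff\'e's lemma gives convergence in distribution. The bound \eqref{tail} was proved in \eqref{dom}.
\end{proof}

\subsection{The proof of Theorem \ref{mainthm}}

Specialize $p_n(X)=\delta_{n1}\sqrt{s/c}$. Then \eqref{measure} is the mixture of the measures $\PP_N$ in which $N$ is Poisson with mean $s$. The hypothesis \eqref{hyp} holds with $\theta=\sqrt{cs}$, $v(\varphi)=2\cos\varphi$ and $d=\beta=1$. By Theorem \ref{local}, the variables $(\lambda_i-2\sqrt{cs})/(cs)^{1/6}$ converge jointly to the Airy ensemble as $s\to\infty$.

To remove the poissonization we use the standard growth process. Put $d_\lambda=\langle p_1^{|\lambda|},\mathbf e_\lambda\rangle$. For $|\mu|=N$ with $d_\mu\neq0$, and $|\lambda|=N+1$, put
$$
\pi(\mu,\lambda)=\frac{c}{N+1}\,\langle p_1\mathbf e_\mu,\mathbf e_\lambda\rangle\,\frac{d_\lambda}{d_\mu}.
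$$
By \eqref{pieri}, these numbers are nonnegative and vanish unless $\mu\subset\lambda$. They sum to $1$ over $\lambda$, because $p_1^*p_1^{N+1}=c^{-1}(N+1)p_1^N$. They carry $\PP_N$ to $\PP_{N+1}$, because $d_\lambda=\sum_\mu d_\mu\langle p_1\mathbf e_\mu,\mathbf e_\lambda\rangle$. Thus the measures $\PP_N$ can be coupled so that every row is nondecreasing in $N$.

With probability tending to $1$, the number $N$ lies between two Poisson variables with means $s_\pm=N\pm N^{3/5}$. Moreover $\sqrt{s_\pm}-\sqrt N=O(N^{1/10})=o(N^{1/6})$. The joint distribution function of the rescaled rows under $\PP_N$ is therefore squeezed, up to $o(1)$, between two functions with the same continuous limit. This proves the theorem.
\qed

\section{The mean value of the first row}

For the Hall--Littlewood measure with $X=Y$, Matsumoto \cite[Section 5]{Mat} compared $\bE(\lambda_1)$ with $2\sum_n(1-t^n)p_n(X)$. This is our $M$ at $q=0$. He observed that the ratio tends to $1$ in four examples with $t\in\{0,-1\}$, showed that it does not in a fifth, and asked when it does. We obtain the following sufficient condition.

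\begin{thm}\label{mean}
Fix $(q,t)\in\mD$ and $0<r<1$. Consider specializations $X=Y$ with $0\le p_n(X)\le r^{n-1}p_1(X)$ for all $n$, for instance summable sequences of variables in $[0,r]$. Then $\bE(\lambda_1)/M\to1$ whenever $M\to\infty$.
\end{thm}

\begin{proof}
Take $\theta=c_1p_1(X)$. Then $a_1=1$ and $0\le a_n\le Cr^n$, so $M$ is of order $\theta$ and
$$
2(1-\cos\varphi)\le v(0)-v(\varphi)\le C\varphi^2 .
$$
Thus \eqref{hyp} holds with $d=1$. By Theorem \ref{local}, $\lambda_1/M\to1$ in probability, and so $\liminf\bE(\lambda_1)/M\ge1$. By \eqref{tail}, $\bE(\lambda_1)\le M+O(M^{1/3})$.
\end{proof}

The theorem contains Examples 5.1--5.4 of \cite{Mat}. In Example 5.5 there, $M$ stays bounded, so the hypothesis $M\to\infty$ cannot be dropped. Neither can the bound $r<1$.

\begin{example}
Let $X=Y$ consist of one variable $x\in(0,1)$. Then $\lambda$ has at most one row, so $\bE(\lambda_1)=\bE(|\lambda|)=\sum_nc_nx^{2n}$, while $M=2\sum_nc_nx^n$. The Ces\`aro means of $c_n$ tend to $1$. Hence, as $x\to1$, we have $M\to\infty$ but $\bE(\lambda_1)/M\to1/4$.
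\qed
\end{example}

It remains open to prove Theorem \ref{local} for unequal specializations, as is done for the $\alpha$-specialized shifted Schur measure in \cite[Theorem 4.6]{Mat}. Proposition \ref{three} does not involve the specializations. For $X\ne Y$, however, the Cauchy--Schwarz inequality loses the factor $\|\Psi_X\|\|\Psi_Y\|/Z$, which is in general exponentially large.

\end{document}
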